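\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1.}}

\title{\Large\textbf{Gaussian and non-Gaussian fluctuations for stochastic elliptic equations on bounded Lipschitz domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For scalar elliptic equations with stationary random coefficients on an arbitrary bounded Lipschitz domain, we determine the size of the fluctuations of the solution and decide when they are Gaussian. The variance is comparable to a truncated fourth moment of the homogenized Green function. For $d\ge3$ it can be of any order $\e^s$ with $d-1<s\le d$. The central limit theorem holds if and only if the same Green function satisfies a Lindeberg condition. This is the case on every Lipschitz domain when $d\neq3$. In dimension three it fails on domains with a thin re-entrant cone. There the fluctuations converge to a field of rank one with a non-Gaussian amplitude, whose tail exponent we compute. The main tool is a pointwise bound on the \emph{relative} homogenization error up to a Lipschitz boundary.

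\smallskip\noindent
\textbf{Key words:} Homogenization error; fluctuation; central limit theorem; boundary Harnack principle; Lipschitz domains.
\end{abstract}

\section{Introduction}

\subsection{Motivation and basic ideas}

In the absence of a boundary, fluctuations in stochastic homogenization are well understood. Macroscopic averages of the solution deviate from their mean by $O(\e^{d/2})$, and the rescaled deviation is asymptotically Gaussian \cite{MO,GM,DGO,DFG,AKM}. Much less is known on non-smooth domains. L.~Wang and Q.~Xu \cite{WX} proved quenched and annealed Calder\'on-Zygmund estimates on Lipschitz domains and applied them to the homogenization error. Their oscillation estimate covers every Lipschitz domain, but their fluctuation estimate needs a $C^1$ (or regular SKT) boundary. The present paper finds out, for scalar equations, what the fluctuations are on a general Lipschitz domain.

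Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain and $\delta(x):=\operatorname{dist}(x,\partial\Omega)$. Given $f,g\in C_0^\infty(\Omega)$ and $a^\e:=a(\cdot/\e)$, we consider
\begin{equation}\label{pde}
-\nabla\cdot a^\e\nabla u_\e=f\ \text{ in }\Omega,\qquad u_\e=0\ \text{ on }\partial\Omega,
\qquad X_\e:=\int_\Omega g\,u_\e .
\end{equation}
The solution with source $g$ is denoted by $v_\e$. The homogenized matrix is $\bar a$, and $\bar u,\bar v$ are the homogenized solutions.

We work with the Gaussian ensemble
\begin{equation}\label{a:1}
a(y)=A(G(y)),\qquad G=c_0*\xi,\qquad 0\le c_0\in C_0^\infty(B_1),\quad\int c_0=1,
\end{equation}
where $\xi$ is white noise on $\R^d$. The function $A\in C^2(\R;\R^{d\times d})$ has symmetric values, and for some $\lambda\in(0,1)$ and all $t\in\R$,
\begin{equation}\label{a:2}
\lambda I\le A(t)\le\lambda^{-1}I,\qquad |A'(t)|+|A''(t)|\le\lambda^{-1},\qquad A'(t)>0 .
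\end{equation}
An example is $A(t)=(2+\tanh t)I$. No smallness of the contrast is assumed. The positivity of $A'$ is used only for lower bounds. These ensembles satisfy the hypotheses of \cite{WX}; see \cite[Section 3.2]{JO}. We write $\langle\cdot\rangle$ for the expectation.

The classical limit variance is the integral of a quadratic form in $\nabla\bar u\otimes\nabla\bar v$, so the theory rests on $L^4$ bounds for gradients. On Lipschitz domains with $d\ge3$, the Calder\'on-Zygmund range for scalar equations ends just above $3$, already for the Laplacian \cite{JK95}. One must therefore expect the boundary to change the answer.

To describe how, fix $0\le f_0\in C_0^\infty(\Omega)$ with $f_0\not\equiv0$, and let $h\in H_0^1(\Omega)$ solve $-\nabla\cdot\bar a\nabla h=f_0$. Near $\partial\Omega$, $h$ is comparable to the homogenized Green function with a fixed pole. Define
\begin{equation}\label{VL}
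b:=\frac h\delta,\qquad
V_\e:=\e^d\int_{\{\delta>\e\}}b^4,\qquad
L_\e:=V_\e^{-1/2}\sup_{\{\delta>\e\}}\e^d\,b^2 .
\end{equation}
Another choice of $f_0$ changes these quantities by bounded factors. Near the boundary, $b(x)$ is comparable to the average density of the homogenized harmonic measure on $\partial\Omega\cap B_{2\delta(x)}(x)$ \cite{CFMS}.

Heuristically, resampling the coefficient in a cell of size $\e$ at $x$ changes $X_\e$ by the energy of that cell, which is about $\e^db(x)^2$. Then $V_\e$ is the sum of the squared influences, and $L_\e$ is the Lindeberg ratio. If $h\lesssim\delta^\alpha$, then
\begin{equation}\label{count}
L_\e\lesssim\e^{\frac d2-2+2\alpha}.
\end{equation}
Any $\alpha>0$ makes this small when $d\ge4$. In the plane one needs $\alpha>1/2$, which holds on Lipschitz domains. In dimension three one needs $\alpha>1/4$, and this can fail.

The difficulty is to estimate the energy of every cell without loss, including the cells that touch the boundary. There $b$ may be very large or very small, and error estimates in global norms give no information. We estimate $\ln(u_\e/\bar u)$ instead. Homogenization and the boundary Harnack principle show that its oscillation at distance $s$ from the boundary is $O((\e/s)^\gamma)$, which is summable over dyadic scales.

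\subsection{Main results and relation to previous works}

We call $(f,g)$ \emph{positive} if both functions are nonnegative and neither vanishes identically. Let $\mathcal N$ be a standard normal variable and $d_W$ the $1$-Wasserstein distance. Assumptions \eqref{a:1} and \eqref{a:2} are in force throughout.

\begin{theorem}[size and Gaussianity]\label{thm:1}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain with $d\ge2$, and let $(f,g)$ be positive. Then, for $0<\e\ll1$,
\begin{equation}\label{A}
\Var(X_\e)\sim V_\e .
\end{equation}
The normalized variable $\widetilde X_\e:=(X_\e-\langle X_\e\rangle)/\sqrt{\Var(X_\e)}$ satisfies
\begin{equation}\label{B}
d_W(\widetilde X_\e,\mathcal N)\lesssim_\theta L_\e^{\theta}\qquad\text{for every }\theta\in(0,1).
\end{equation}
Along any sequence $\e_n\to0$,
\begin{equation}\label{C}
\widetilde X_{\e_n}\to\mathcal N\ \text{ in law}\quad\Longleftrightarrow\quad L_{\e_n}\to0 .
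\end{equation}
If $d\ne3$, then $L_\e\lesssim\e^\beta$ for some $\beta>0$, so the central limit theorem holds on every bounded Lipschitz domain. If $d=3$, there is a bounded Lipschitz domain on which it fails along every sequence.
\end{theorem}

The next result marks the exact range of the classical theory.

\begin{theorem}[classical and anomalous scaling]\label{thm:2}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain. If $b\in L^4(\Omega)$, then for all $f,g\in C_0^\infty(\Omega)$ the variable $\e^{-d/2}(X_\e-\langle X_\e\rangle)$ converges in law to a centered Gaussian with variance
\begin{equation}\label{D}
\int_\Omega\mathcal Q_{ijkl}\,\partial_i\bar u\,\partial_j\bar v\,\partial_k\bar u\,\partial_l\bar v ,
\end{equation}
where the tensor $\mathcal Q$ in \eqref{Q} depends only on the ensemble. This applies to all planar Lipschitz domains and to all $C^1$ domains.

If $b\notin L^4(\Omega)$, then $\e^{-d}\Var(X_\e)\to\infty$ for every positive pair. For $d\ge3$ one always has $V_\e\lesssim\e^{d-1+\alpha}$ with some $\alpha>0$, and for each $s\in(d-1,d)$ there is a bounded Lipschitz domain with $V_\e\sim\e^s$.
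\end{theorem}

Finally, we identify a non-Gaussian limit. We say that a bounded Lipschitz domain $\Omega\subset\R^3$ has a \emph{conical point of exponent $\nu$} if the following hold:
\begin{itemize}
\item near $0\in\partial\Omega$, it coincides with an open cone $K$ with vertex $0$;
\item $\partial\Omega\setminus\{0\}$ is of class $C^2$;
\item the positive $\bar a$-harmonic function $H_0$ in $K$ that vanishes on $\partial K$ is homogeneous of degree $\nu$.
\end{itemize}
Complements of circular cones, in coordinates where $\bar a=I$, realize every $\nu\in(0,1)$, with $\nu\to0$ as the removed cone becomes thin. We fix a normalization of $H_0$ and put $\kappa(f):=\lim_{x\to0}\bar u(x)/H_0(x)$.

\begin{theorem}[non-Gaussian limit]\label{thm:3}
Let $\Omega\subset\R^3$ have a conical point of exponent $\nu$. For positive $(f,g)$,
\begin{equation}\label{E}
\Var(X_\e)\sim
\begin{cases}
\e^3,&\nu>1/4,\\
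\e^3\ln(1/\e),&\nu=1/4,\\
\e^{2+4\nu},&\nu<1/4,
\end{cases}
\end{equation}
and the central limit theorem holds exactly when $\nu\ge1/4$. If $\nu<1/4$, there is a centered random variable $Z$, determined by the coefficient field, $K$ and $H_0$, such that for all $f,g\in C_0^\infty(\Omega)$
\begin{equation}\label{F}
\e^{-1-2\nu}\big(X_\e-\langle X_\e\rangle\big)\longrightarrow\kappa(f)\kappa(g)\,Z\qquad\text{in }L^2(\PP).
\end{equation}
Its tails satisfy
\begin{equation}\label{G}
-\ln\PP(\pm Z>t)\sim t^{\frac3{1+2\nu}}\qquad\text{for }t\gg1 .
\end{equation}
\end{theorem}

\begin{remark}
\emph{The exponent in \eqref{G} lies strictly between $2$ and $3$. By \eqref{F}, the leading fluctuation of $u_\e$ in the whole interior of $\Omega$ is one deterministic profile times one random number. That number is generated by the medium at distance $O(\e)$ from the vertex.}
\end{remark}

Normal approximation for the effective conductance was proved by J.~Nolen \cite{Nolen} on the torus, and by M.~Biskup, M.~Salvi and T.~Wolff \cite{BSW} on boxes at small contrast. The tensor $\mathcal Q$ goes back to J.-C.~Mourrat and F.~Otto \cite{MO}. The whole-space limit \eqref{D} is due to Y.~Gu and J.-C.~Mourrat \cite{GM}, and its pathwise structure was found by M.~Duerinckx, A.~Gloria and F.~Otto \cite{DGO}.

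On bounded domains, the closest result is \cite[Theorem 1.5]{WX}. It bounds the two-scale error of the homogenization commutator against interior test functions on $C^1$ and regular SKT domains, and does not address limit laws. Boundary regularity for random operators is developed in \cite{WX2,BFJR}, and planar corners are treated in \cite{JRS}. Large-scale harmonic measure in the periodic setting is studied in \cite{SZ}. We know of no earlier result on the order of the variance on general Lipschitz domains, and of no earlier non-Gaussian limit produced by the shape of the domain.

Several ingredients are borrowed. The iteration over scales follows M.~Avellaneda and F.~Lin \cite{AL} and S.~Armstrong and C.~Smart \cite{AS}, with the boundary Harnack principle in place of Schauder theory. The local approximation step is a variant of \cite[Lemma 2.2]{WX}. The use of S.~Chatterjee's second-order Poincar\'e inequality \cite{Cha} in homogenization is due to \cite{Nolen}. Lower bounds on the variance by monotonicity appear in J.~Wehr's work \cite{Wehr}. Proving concentration by comparison with a typical configuration is an idea of M.~Talagrand \cite{Tal}.

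Our proofs use the maximum principle and the Gaussian structure. Systems, Neumann conditions and other ensembles are not covered.

\subsection{Organization of the paper}

Section \ref{sec:2} collects the known results that we use. Section \ref{sec:3} proves the relative error estimate and deduces bounds on the energy of each cell. Section \ref{sec:4} treats in turn the variance, the central limit theorem, the classical scaling and conical points, and ends with the proofs of the three theorems. Section \ref{sec:5} is an appendix with the deterministic estimates on $V_\e$ and $L_\e$.

\subsection{Notations}

\begin{enumerate}
\item \emph{Estimates.} The constants $c$, $C$ and those implicit in $\lesssim$ and $\sim$ may depend on $\Omega$, $f$, $g$, $f_0$, the ensemble and displayed exponents. They are deterministic and independent of $\e$. We write $\|F\|_p:=\langle|F|^p\rangle^{1/p}$.
\item \emph{Geometry.} For $x_*\in\partial\Omega$ we set $\Omega_r=\Omega_r(x_*):=\Omega\cap B_r(x_*)$. We fix points $P_r=P_r(x_*)\in\Omega_r$ with $\delta(P_r)\ge cr$. For $z\in\Z^d$ and $S\subset\Z^d$, we set $\Box_z:=z+[0,1)^d$ and $\Box_S:=\bigcup_{z\in S}\Box_z$.
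\item \emph{Derivatives.} $D_yF$ is the Malliavin derivative with respect to $\xi(y)$, and $DF[k]:=\int k(y)D_yF\,dy$. The operator $\mathcal L$ acts as multiplication by $n$ on the $n$-th Wiener chaos. Repeated coordinate indices are summed.
\end{enumerate}

\section{Preliminaries}\label{sec:2}

Let $(\phi,\sigma)$ be the extended corrector. Thus $\nabla\cdot a(e_i+\nabla\phi_i)=0$, and $\sigma_i$ is skew-symmetric with $\nabla\cdot\sigma_i=a(e_i+\nabla\phi_i)-\bar ae_i$.

\begin{lemma}[random radius]\label{lem:chi}
All moments of $\nabla\phi$ are finite. For every sufficiently large $C_0$ there is a stationary field $\chi\ge C_0$, with all moments finite, such that
\begin{equation}\label{sub}
\inf_{c}\fint_{B_r(y)}|(\phi,\sigma)-c|^2\le r\qquad\text{for all }r\ge\chi(y).
\end{equation}
Moreover, if $-\nabla\cdot a\nabla u=F$ in $B_R(y)$ and $1\le r\le R$, then
\begin{equation}\label{lip}
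\fint_{B_r(y)}|\nabla u|^2\lesssim\chi(y)^d\Big(\fint_{B_R(y)}|\nabla u|^2+R^2\sup_{B_R(y)}|F|^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \cite[Proposition 4.1]{JO}, as recorded in \cite[Lemma 2.1]{WX}, for all $p<\infty$ we have $\|\nabla\phi\|_p\lesssim1$ and $\|(\phi,\sigma)(y)-(\phi,\sigma)(0)\|_p\lesssim\ln^{1/2}(2+|y|)$. Let $\chi(y)$ be the least number $\ge C_0$ for which \eqref{sub} holds. Chebyshev's inequality and a union bound over dyadic radii give its moments. For $F=0$, \eqref{lip} follows from the mean-value property in \cite[Theorem 1]{GNO}.

For general $F$, let $u_j$ be the $a$-harmonic function with the boundary values of $u$ in $B_{2^{-j}R}(y)$. The root mean square of $\nabla(u-u_j)$ on that ball is $\lesssim2^{-j}R\sup|F|$. Apply the homogeneous estimate to $u_0$ and to each $u_{j+1}-u_j$, and sum.
\end{proof}

\begin{lemma}[boundary Harnack principle \cite{CFMS,JK82,Kenig}]\label{lem:bhp}
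There are $r_0>0$, $\alpha\in(0,1)$, $N\ge1$ and $\ell\ge4$ such that the following holds, uniformly over all symmetric coefficient fields with ellipticity $\lambda$. Let $x_*\in\partial\Omega$ and $r\le r_0$. Let $u,v>0$ solve the same homogeneous equation in $\Omega_{\ell r}$ and vanish on $\partial\Omega\cap B_{\ell r}(x_*)$. Then
\begin{gather}
\big(\delta(x)/r\big)^Nu(P_r)\lesssim u(x)\lesssim\big(\delta(x)/r\big)^\alpha u(P_r)\qquad\text{for }x\in\Omega_r,\label{B1}\\
\sup_{\Omega_s}\ln\frac uv-\inf_{\Omega_s}\ln\frac uv\lesssim(s/r)^\alpha\qquad\text{for }s\le r.\label{B2}
\end{gather}
If $u\in H_0^1(\Omega)$ is the solution with a source $0\le f\in C_0^\infty(\Omega)$, $f\not\equiv0$, then
\begin{equation}\label{B3}
\delta^N\lesssim u\lesssim\delta^\alpha\qquad\text{in }\Omega .
\end{equation}
\end{lemma}

We decrease $r_0$ so that all sources vanish in the boundary balls used below. For $0\le f\not\equiv0$, \eqref{B2} and \eqref{B3} give $\bar u\sim h$. Every $f\in C_0^\infty(\Omega)$ is a difference of two such sources. Harnack's inequality gives
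\begin{equation}\label{slow}
b(x)\sim b(x')\qquad\text{if }|x-x'|\lesssim\min\{\delta(x),\delta(x')\},
\end{equation}
and in particular
\begin{equation}\label{ball}
\delta(x)^d\,b(x)^4\lesssim\int_{B_{\delta(x)/2}(x)}b^4 .
\end{equation}

\begin{lemma}[Gaussian calculus]\label{lem:gauss}
Let $F$ be centered, with $F$, $\|DF\|_{L^2}$ and $\|D^2F\|_{L^2}$ in $L^4(\PP)$. Then
\begin{equation}\label{G1}
\int\langle D_yF\rangle^2dy\le\Var(F)=\int\big\langle D_yF\,(1+\mathcal L)^{-1}D_yF\big\rangle dy\le\int\langle|D_yF|^2\rangle dy .
\end{equation}
If $\Var(F)=1$, then
\begin{equation}\label{G2}
d_W(F,\mathcal N)\lesssim\big\|\,\|D^2F\|_{\rm op}\big\|_4\;\big\|\,\|DF\|_{L^2}\big\|_4 .
\end{equation}
For $S\subset\Z^d$, let $F^S$ be the conditional expectation of $F$ given $\xi|_{\Box_S}$. If $S_1,S_2,S_3$ partition $\Z^d$, then
\begin{equation}\label{G3}
\|F-F^{S_1}-F^{S_2}\|_2^2\le\int_{\Box_{S_3}}\langle|D_yF|^2\rangle dy+\int_{\Box_{S_1}}\int_{\Box_{S_2}}\langle|D_yD_{y'}F|^2\rangle dy'dy .
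\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{G1} is read off from the chaos expansion \cite{NP}, and \eqref{G2} is \cite[Theorem 1.1]{NPR}. For \eqref{G3}, split $F$ into orthogonal components of degree $n_i$ in $\xi|_{\Box_{S_i}}$, $i=1,2,3$. The left side counts once each component with $n_3+n_1n_2\ge1$. The right side counts each component $n_3+n_1n_2$ times.
\end{proof}

We also use two standard facts on a Gaussian measure $\PP$ with Cameron-Martin unit ball $\mathcal B$. The first is Borell's inequality \cite{Borell}, and the second follows from the Cameron-Martin formula and the Cauchy-Schwarz inequality:
\begin{gather}
\PP(\mathcal G+s\mathcal B)\ge1-e^{-s^2/2}\qquad\text{if }\PP(\mathcal G)\ge1/2,\label{G4}\\
\PP(\xi+k\in\mathcal G)^2\le e^{\|k\|_{L^2}^2}\,\PP(\xi\in\mathcal G).\label{G5}
\end{gather}

\section{Relative estimates up to the boundary}\label{sec:3}

\subsection{Pointwise estimates}

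\begin{proposition}[relative error]\label{P:rel}
Let $0\le f\in C_0^\infty(\Omega)$, $f\not\equiv0$, and $0<\e\ll1$. There is $\gamma>0$ such that for every $x\in\Omega$ with $\delta(x)\ge\e$, and with $\chi:=\chi(x/\e)$,
\begin{equation}\label{rel}
\Big|\ln\frac{u_\e(x)}{\bar u(x)}\Big|\lesssim
\begin{cases}
(\e/\delta(x))^\gamma&\text{if }\delta(x)\ge\e\chi,\\
\ln\chi&\text{otherwise}.
\end{cases}
\end{equation}
In particular, for all $p<\infty$,
\begin{equation}\label{mom}
\|u_\e(x)/h(x)\|_p+\|h(x)/u_\e(x)\|_p\lesssim_p1 .
\end{equation}
\end{proposition}

In the rest of this subsection $x$ and $\chi$ are as in the proposition, and $x_*$ is a boundary point nearest to $x$.

\begin{lemma}[approximation in the uniform norm]\label{lem:app}
There is $\gamma_0\in(0,1)$ with the following properties.

\emph{(a)} If $\e\chi\le\operatorname{diam}\Omega$, then $\sup_\Omega|u_\e-\bar u|\lesssim\e^{\gamma_0}$.

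\emph{(b)} Let $\max\{\delta(x),\e\chi\}\le r\le r_0$. Let $\bar u_r$ be $\bar a$-harmonic in $\Omega_{\ell r}(x_*)$ with the boundary values of $u_\e$. Then
\[
\sup_{\Omega_{\ell r}}|u_\e-\bar u_r|\lesssim(\e/r)^{\gamma_0}u_\e(P_r),
\]
with a constant independent of $f$ and $C_0$.
\end{lemma}

\begin{proof}
In case (a), put $U=\Omega$, $\tilde u=\bar u$ and $\epsilon=\e$. In case (b), put $U=\Omega_{\ell r}$ and $\tilde u=\bar u_r$, and rescale so that $r=1$ and $u_\e(P_r)=1$. This replaces $\e$ by $\epsilon=\e/r$, and \eqref{B1} bounds $u_\e$ on $\Omega_{2\ell r}$.

In both cases $U$ lies in a ball centered at $x$ of radius $\sim1$. By \eqref{sub}, after subtracting constants from the correctors,
\[
\|\epsilon(\phi,\sigma)(\cdot/\epsilon)\|_{L^2(U)}\lesssim\epsilon^{1/2}.
\]
The complement of $U$ has uniformly positive density at every point of $\partial U$. The estimates of De Giorgi-Nash and Meyers, applied first to $u_\e$ and then to $\tilde u$, therefore bound both functions in $C^{\beta}(\overline U)\cap W^{1,p}(U)$ for some $\beta>0$ and $p>2$.

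Let $\zeta$ be a cut-off function that vanishes within distance $\eta$ of $\partial U$, equals $1$ beyond distance $2\eta$, and has $|\nabla\zeta|\lesssim\eta^{-1}$. The function $\rho:=u_\e-\tilde u-\epsilon\phi_i^\epsilon\zeta\partial_i\tilde u$ belongs to $H_0^1(U)$ and satisfies
\[
-\nabla\cdot a^\epsilon\nabla\rho=\nabla\cdot\Big[\epsilon(a^\epsilon\phi_i^\epsilon-\sigma_i^\epsilon)\nabla(\zeta\partial_i\tilde u)+(a^\epsilon-\bar a)(1-\zeta)\nabla\tilde u\Big].
\]
Interior estimates give $|\nabla(\zeta\nabla\tilde u)|\lesssim\eta^{-2}$, and the set $\{\zeta\ne1\}\cap U$ has measure $\lesssim\eta$. The energy estimate and Poincar\'e's inequality yield
\[
\|u_\e-\tilde u\|_{L^2(U)}\lesssim\eta^{-2}\epsilon^{1/2}+\eta^{\frac12-\frac1p}.
\]
Take $\eta=\epsilon^{1/8}$, extend $u_\e-\tilde u$ by zero, and interpolate with the H\"older bound.
\end{proof}

\pf{Proposition \ref{P:rel}}
Put $q:=\ln(u_\e/\bar u)$, $s_0:=\max\{\delta(x),\e\chi\}$ and $\tau:=\gamma_0/(4N)$.

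\step{1} \emph{Large scales.} If $\e\chi\le\operatorname{diam}\Omega$, then Lemma \ref{lem:app}(a) and \eqref{B3} give
\begin{equation}\label{top}
|q(x')|\lesssim\e^{\gamma_0/2}\qquad\text{whenever }\delta(x')\gtrsim\e^{2\tau}.
\end{equation}
Suppose that $s_0\ge\e^{2\tau}$. If $s_0=\delta(x)$, then \eqref{top} proves \eqref{rel}. Otherwise $\chi\ge\e^{-1/2}$, and \eqref{B3} gives $|q(x)|\lesssim\ln(1/\e)\lesssim\ln\chi$. From now on we assume $s_0<\e^{2\tau}$.

\step{2} \emph{Oscillation at one scale.} Let $s_0\le s\le\e^{2\tau}$ and $r:=s(s/\e)^\tau$. Then $r\le\e^\tau\le r_0$. Since $s/\e\ge C_0$, we also have $r\ge2s$ if $C_0$ is large. Set
\[
T_s:=\{x'\in\Omega_{2s}(x_*):\ \delta(x')\ge cs\},
\]
with $c\le1$ so small that $T_s$ contains $P_s$ and $P_{2s}$. By \eqref{B1}, $u_\e\gtrsim(s/r)^Nu_\e(P_r)$ on $T_s$. Hence Lemma \ref{lem:app}(b) gives
\[
\Big|\frac{\bar u_r}{u_\e}-1\Big|\lesssim\Big(\frac\e r\Big)^{\gamma_0}\Big(\frac rs\Big)^N\le\Big(\frac\e s\Big)^{\gamma_0/2}\qquad\text{on }T_s .
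\]
For $C_0$ large, the left side is at most $1/2$, so the same bound holds for $|\ln(\bar u_r/u_\e)|$.

The functions $\bar u_r$ and $\bar u$ are positive solutions of the \emph{same} equation in $\Omega_{\ell r}$, and both vanish on $\partial\Omega\cap B_{\ell r}(x_*)$. By \eqref{B2}, the oscillation of $\ln(\bar u_r/\bar u)$ on $\Omega_{2s}$ is $\lesssim(s/r)^\alpha=(\e/s)^{\tau\alpha}$. With $\gamma:=\tau\alpha$, we conclude that
\begin{equation}\label{osc}
\sup_{T_s}q-\inf_{T_s}q\lesssim(\e/s)^\gamma .
\end{equation}

\step{3} \emph{Summation.} Add \eqref{osc} over the scales $s=2^js_0\le\e^{2\tau}$, and use \eqref{top} at the last one. This gives $|q|\lesssim(\e/s_0)^\gamma$ on $T_{s_0}$.

If $s_0=\delta(x)$, then $x\in T_{s_0}$ and we are done. Otherwise, \eqref{B1} applied to $u_\e$ and to $\bar u$ gives $|q(x)-q(P_{s_0})|\lesssim\ln(2s_0/\delta(x))\lesssim\ln\chi$. This proves \eqref{rel}. It follows that $\chi^{-C}\lesssim u_\e(x)/h(x)\lesssim\chi^C$, which gives \eqref{mom}.
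\qed

\subsection{Annealed estimates on cells}

For $z\in\Z^d$, define the cell and its energy by
\[
C_z:=\Omega\cap\e\big(z+(-1,2)^d\big),\qquad E_z:=\int_{C_z}\big(|\nabla u_\e|^2+|\nabla v_\e|^2\big).
\]
If $C_z\ne\emptyset$, choose $x_z\in\Omega$ with $\delta(x_z)\ge2\e$ and $|x_z-\e z|\lesssim\e$, and put $w_z:=\e^db(x_z)^2$. Otherwise put $w_z:=0$. By \eqref{slow},
\begin{equation}\label{disc}
\sum_zw_z^2\sim V_\e,\qquad\max_zw_z\sim L_\e V_\e^{1/2}.
\end{equation}

\begin{proposition}\label{P:cell}
For all $f,g\in C_0^\infty(\Omega)$, $p<\infty$ and $z\in\Z^d$, we have $\|E_z\|_p\lesssim_pw_z$.
\end{proposition}

\begin{proof}
By linearity, it suffices to treat $u_\e$ with $0\le f\not\equiv0$. Write $\delta_z:=\delta(x_z)$, and fix $C_*$ large. If $\delta_z\le C_*\e$, the boundary Caccioppoli inequality and \eqref{B1} give
\[
\int_{C_z}|\nabla u_\e|^2\lesssim\e^{d-2}u_\e(x_z)^2 .
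\]
If $\delta_z>C_*\e$, then $C_z\subset B_{C\e}(x_z)\subset B_{\delta_z/4}(x_z)$. We apply \eqref{lip} between these two balls, and then the inequalities of Caccioppoli and Harnack. If $B_{\delta_z/2}(x_z)$ meets the support of $f$, we use instead that $\delta_z\sim1$ and $u_\e\sim1$ on this ball. In all cases,
\[
\int_{C_z}|\nabla u_\e|^2\lesssim\e^d\chi(x_z/\e)^d\,\delta_z^{-2}u_\e(x_z)^2 .
\]
Now apply \eqref{mom} and H\"older's inequality.
\end{proof}

\section{Fluctuations}\label{sec:4}

In this section we write $X,u,v$ for $X_\e,u_\e,v_\e$. Under an integral in $x$, the symbol $A'$ stands for $A'(G(x/\e))$.

\subsection{Variance estimates}

\begin{proposition}\label{P:var}
For all $f,g\in C_0^\infty(\Omega)$, we have $\Var(X)\lesssim V_\e$. If $(f,g)$ is positive, then also $\Var(X)\gtrsim V_\e$.
\end{proposition}

For $k\in L^2(\R^d)$ we put $k_z:=k1_{\Box_z}$.

\begin{lemma}[sensitivity]\label{lem:sens}
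We have
\begin{equation}\label{S1}
D_yX=-\int_\Omega c_0(x/\e-y)\,\nabla v\cdot A'\nabla u\,dx,\qquad|D_yX|\lesssim E_z\quad\text{for }y\in\Box_z .
\end{equation}
For $k,k'\in L^2(\R^d)$,
\begin{align}
|D^2X[k,k']|^2&\lesssim\Big(\sum_zE_z\|k_z\|_{L^1}^2\Big)\Big(\sum_zE_z\|k'_z\|_{L^1}^2\Big),\label{S2}\\
|X(\xi+k)-X(\xi)|&\lesssim\sum_zE_z\min\{1,\|k_z\|_{L^2}\},\label{S3}\\
|X(\xi+k)-X(\xi)-DX[k]|&\lesssim\sum_zE_z\|k_z\|_{L^2}^2 .\label{S4}
\end{align}
All energies $E_z$ are evaluated at $\xi$.
\end{lemma}

\begin{proof}
Put $\dot G:=(c_0*k)(\cdot/\e)$, so that $|\dot G|\lesssim\sum_z\|k_z\|_{L^1}1_{C_z}$ in $\Omega$. Let $m$ be the change of $a^\e$ when $\xi$ is replaced by $\xi+k$, and let $u'$ be the new solution. Then
\[
|m|\lesssim\min\{1,|\dot G|\},\qquad|m-A'\dot G|\lesssim\dot G^2 .
\]
Testing the equations with one another gives
\begin{equation}\label{exact}
X(\xi+k)-X(\xi)=-\int_\Omega\nabla v\cdot m\nabla u-\int_\Omega m\nabla v\cdot\nabla(u'-u).
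\end{equation}
The energy estimate gives $\|\nabla(u'-u)\|_{L^2}\le\lambda^{-1}\|m\nabla u\|_{L^2}$. So the last integral in \eqref{exact} is $\lesssim\int|m|^2(|\nabla u|^2+|\nabla v|^2)$. Since $|m|^2\lesssim|m|$ and the cells have bounded overlap, \eqref{S1}, \eqref{S3} and \eqref{S4} follow.

Next, differentiate $DX[k]=-\int\dot G\,\nabla v\cdot A'\nabla u$ in the direction $k'$, and let $\dot G'$ correspond to $k'$. One term contains $A''\dot G\dot G'$. The other two contain $\nabla Du[k']$ and $\nabla Dv[k']$, whose $L^2$ norms are $\lesssim\|\dot G'\nabla u\|_{L^2}$ and $\lesssim\|\dot G'\nabla v\|_{L^2}$. The Cauchy-Schwarz inequality gives \eqref{S2}.
\end{proof}

For fixed $\e$, $X$ is thus a $C^2$ function of $G\in C(\overline\Omega/\e)$ with bounded derivatives, and Lemma \ref{lem:gauss} applies to it.

\begin{lemma}[first chaos near the boundary]\label{lem:low}
Let $(f,g)$ be positive. There are $r_1>0$ and $C_1\ge2$ such that for $x_*\in\partial\Omega$ and $C_1\e\le r\le r_1$,
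\begin{equation}\label{low}
-\fint_{B_{r/\e}(x_*/\e)}\langle D_yX\rangle\,dy\gtrsim\e^d\,b(P_r)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $C_1$ so that $\delta(P_r)\ge\e$. Let $B$ be the ball in \eqref{low} and $\psi:=(c_0*1_B)(\cdot/\e)$. Then $1_{\Omega_{r/2}}\le\psi\le1_{\Omega_{2r}}$ in $\Omega$, and
\[
-\int_BD_yX\,dy=\int_\Omega\psi\,\nabla v\cdot A'\nabla u .
\]
Put $\mu:=v(P_r)/u(P_r)$ and $J:=r^{d-2}u(P_r)^2$. By \eqref{B2} and \eqref{B3}, $\mu\sim1$ and $|v-\mu u|\lesssim r^\alpha u$ in $\Omega_{4r}$. Caccioppoli's inequality and \eqref{B1} give
\[
\int_{\Omega_{2r}}|\nabla u|^2\lesssim J,\qquad\int_{\Omega_{2r}}|\nabla(v-\mu u)|^2\lesssim r^{2\alpha}J .
\]
Therefore
\begin{equation}\label{low1}
-\int_BD_yX\,dy\ge c\int_{\Omega_{r/2}}\nabla u\cdot A'\nabla u-Cr^\alpha J .
\end{equation}

Extended by zero, $u$ vanishes on a fixed fraction of $B_{r/2}(x_*)$ and is $\gtrsim u(P_r)$ on another fixed fraction. By the $L^1$ Poincar\'e inequality,
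\[
\int_{\Omega_{r/2}}|\nabla u|\gtrsim r^{d-1}u(P_r).
\]
Let $\vartheta$ be the fraction of $B_{r/2}(x_*)$ on which $|G(\cdot/\e)|>M$. That set contributes at most $C\vartheta^{1/2}r^{d-1}u(P_r)$ to the last integral. Also $\langle\vartheta\rangle=\PP(|G(0)|>M)$. Fix $M$ so large that, with probability at least $3/4$, the set $\{|G(\cdot/\e)|\le M\}$ carries half of the lower bound. Since $A'\ge cI$ on $[-M,M]$, on this event $\int_{\Omega_{r/2}}\nabla u\cdot A'\nabla u\gtrsim J$.

By \eqref{mom}, $J\gtrsim r^db(P_r)^2$ with probability at least $3/4$, and $\langle J\rangle\lesssim r^db(P_r)^2$. The integral on the right of \eqref{low1} is always nonnegative. Taking the expectation,
\[
-\int_B\langle D_yX\rangle\,dy\ge(c-Cr^\alpha)\,r^db(P_r)^2 .
\]
Choose $r_1$ small and divide by $|B|\sim(r/\e)^d$.
\end{proof}

\pf{Proposition \ref{P:var}}
The upper bound follows from \eqref{G1}, \eqref{S1}, Proposition \ref{P:cell} and \eqref{disc}.

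For the lower bound, let $\mathcal M$ be the uncentered Hardy-Littlewood maximal operator and $r_2:=r_1/C_1$. If $\e<\delta(x)\le r_2$, apply \eqref{low} at a nearest boundary point with $r=C_1\delta(x)$. By \eqref{slow},
\[
\mathcal M\big(\langle DX\rangle\big)(x/\e)\gtrsim\e^db(x)^2 .
\]
The maximal inequality in $L^2$ and \eqref{G1} yield
\[
\Var(X)\ge\|\langle DX\rangle\|_{L^2}^2\gtrsim\e^d\int_{\{\e<\delta\le r_2\}}b^4\gtrsim V_\e .
\]
The last step uses that $b\sim1$ on $\{\delta\ge r_2/2\}$.
\qed

\subsection{The central limit theorem}

\begin{proposition}\label{P:clt}
Let $f,g\in C_0^\infty(\Omega)$ and $\Var(X_\e)>0$. For $\theta\in(0,1)$,
\begin{equation}\label{clt}
d_W(\widetilde X_\e,\mathcal N)\lesssim_\theta L_\e^\theta\,\frac{V_\e}{\Var(X_\e)} .
\end{equation}
Conversely, if $(f,g)$ is positive, $\e_n\to0$ and $\widetilde X_{\e_n}\to\mathcal N$ in law, then $L_{\e_n}\to0$.
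\end{proposition}

The converse rests on the fact that cells of large influence produce tails lighter than those of any Gaussian.

\begin{lemma}[concentration]\label{lem:conc}
For $T\subset S\subset\Z^d$ and $s\ge1$,
\begin{equation}\label{conc}
\PP\Big(|X^S-\langle X\rangle|>C\sum_{z\in T}w_z+Cs\Big(\sum_{z\in S\setminus T}w_z^2\Big)^{1/2}\Big)\le e^{-s^2/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $W_1:=\sum_Tw_z$ and $W_2:=(\sum_{S\setminus T}w_z^2)^{1/2}$. By \eqref{G1}, \eqref{S1} and Proposition \ref{P:cell}, $\|X^S-\langle X\rangle\|_2\lesssim W_1+W_2$. Hence, for $C$ large, the event
\[
\mathcal G:=\Big\{|X^S-\langle X\rangle|\le C(W_1+W_2),\ \ \sum_TE_z^S\le CW_1,\ \ \sum_{S\setminus T}(E_z^S)^2\le CW_2^2\Big\}
\]
has probability at least $1/2$.

We regard $X^S$ and $E_z^S$ as functions of the Gaussian element $c_0*(1_{\Box_S}\xi)$ of $C(\overline\Omega/\e)$. Let $k$ be supported in $\Box_S$ with $\|k\|_{L^2}\le s$. Integrating \eqref{S3} over the noise outside $\Box_S$, we find on $\mathcal G$ that
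\[
|X^S(\xi+k)-X^S(\xi)|\lesssim\sum_TE_z^S+\sum_{S\setminus T}E_z^S\|k_z\|_{L^2}\lesssim W_1+sW_2 .
\]
Now apply \eqref{G4}.
\end{proof}

\pf{Proposition \ref{P:clt}}

\step{1} \emph{Proof of \eqref{clt}.} By \eqref{S1} and Proposition \ref{P:cell}, $\|\,\|DX\|_{L^2}\|_4\lesssim V_\e^{1/2}$. By \eqref{S2}, $\|D^2X\|_{\rm op}\lesssim\max_zE_z$. For $p\ge4$ and any $S\subset\Z^d$,
\begin{equation}\label{max}
\big\|\max_{z\in S}E_z\big\|_4\le\Big(\sum_{z\in S}\|E_z\|_p^p\Big)^{1/p}\lesssim_p\big(\max_{z\in S}w_z\big)^{1-\frac2p}\,V_\e^{1/p}.
\end{equation}
For $S=\Z^d$, the right side is $\lesssim L_\e^{1-2/p}V_\e^{1/2}$ by \eqref{disc}. Since $L_\e\lesssim1$, \eqref{G2} with $p$ large gives \eqref{clt}.

\step{2} \emph{Sorting the cells.} Suppose that the converse fails. Put
\[
Y_n:=V_{\e_n}^{-1/2}\big(X_{\e_n}-\langle X_{\e_n}\rangle\big),\qquad\hat w_z:=V_{\e_n}^{-1/2}w_z,\qquad\hat E_z:=V_{\e_n}^{-1/2}E_z .
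\]
By Proposition \ref{P:var}, we may pass to a subsequence along which $L_{\e_n}\ge c>0$ and $Y_n$ converges in law to a Gaussian. Since $\sum\hat w_z^2\lesssim1$, we may also assume that the limits
\[
m_j:=\lim_{n\to\infty}\sum_{\hat w_z\ge2^{-j}}\hat w_z^2
\]
exist for all $j\in\mathbb N$. They increase to some $m_\infty<\infty$. Choose $\eta_n\to0$ so slowly that the sums of $\hat w_z^2$ over $\{\hat w_z\ge\eta_n\}$ and over $\{\hat w_z\ge\eta_n^4\}$ both tend to $m_\infty$. Define
\[
S_1:=\{\hat w_z\ge\eta_n\},\qquad S_2:=\{\hat w_z<\eta_n^4\},\qquad S_3:=\Z^d\setminus(S_1\cup S_2).
\]
Then $\sum_{S_3}\hat w_z^2\to0$ and $\sum_{S_1}\hat w_z\lesssim\eta_n^{-1}$.

\step{3} \emph{Asymptotic independence.} By \eqref{S2} and duality, for a.e.\ $y\in\Box_z$,
\[
\int_{\Box_{S_2}}|D_yD_{y'}Y_n|^2dy'\lesssim\hat E_z\max_{z'\in S_2}\hat E_{z'} .
\]
By \eqref{max} with $p=4$, $\|\max_{S_2}\hat E_{z'}\|_4\lesssim\eta_n^2$. So \eqref{G3} gives
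\[
\|Y_n-Y_n^{S_1}-Y_n^{S_2}\|_2^2\lesssim\sum_{S_3}\hat w_z^2+\eta_n\longrightarrow0 .
\]
The variables $Y_n^{S_1}$ and $Y_n^{S_2}$ are independent. They are bounded in $L^4(\PP)$ by \eqref{conc} with $T=\emptyset$. Along a further subsequence they converge in law to independent variables whose sum is Gaussian. By Cram\'er's decomposition theorem \cite{Cramer}, the limit of $Y_n^{S_1}$ is a centered, possibly degenerate, Gaussian. Its variance is $\varsigma^2:=\lim\Var(Y_n^{S_1})$.

\step{4} \emph{We have $\varsigma=0$.} Fix $j$, and apply \eqref{conc} with $S=S_1$ and $T=\{\hat w_z\ge2^{-j}\}$. Here $\sum_T\hat w_z\lesssim2^j$ and $\sum_{S_1\setminus T}\hat w_z^2\to m_\infty-m_j$. In the limit,
\[
\PP\big(\varsigma|\mathcal N|>C2^j+Cs\sqrt{m_\infty-m_j}\big)\le e^{-s^2/2}\qquad\text{for all }s\ge1 .
\]
Letting $s\to\infty$ gives $\varsigma^2\lesssim m_\infty-m_j$. Then let $j\to\infty$.

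\step{5} \emph{We have $\varsigma>0$.} Since $L_{\e_n}\ge c$, there is $x$ with $\delta(x)>\e_n$ and $\e_n^db(x)^2\gtrsim V_{\e_n}^{1/2}$. If $\delta(x)\ge2\e_n$, then \eqref{ball} gives $(\delta(x)/\e_n)^dV_{\e_n}\lesssim V_{\e_n}$. Hence $\delta(x)\lesssim\e_n$ in any case.

Let $B$ be the ball in \eqref{low} for a nearest boundary point and $r=C_1\delta(x)$. Its radius is $\sim1$. By \eqref{slow}, each $z$ with $\Box_z\cap B\ne\emptyset$ and $C_z\neq\emptyset$ has $\hat w_z\gtrsim1$, so it belongs to $S_1$ for large $n$. Thus \eqref{G1} and \eqref{low} give
\[
\Var(Y_n^{S_1})\ge\int_{\Box_{S_1}}\langle D_yY_n\rangle^2dy\ge\int_B\langle D_yY_n\rangle^2dy\gtrsim1 .
\]
This contradicts Step 4.
\qed

\subsection{The classical scaling}

Define a stationary field $\Psi$ and the tensor $\mathcal Q$ by
\begin{equation}\label{Q}
\begin{aligned}
\Psi_{ij}(y)&:=\int c_0(y'-y)\,\big[(e_j+\nabla\phi_j)\cdot A'(G)(e_i+\nabla\phi_i)\big](y')\,dy',\\
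\mathcal Q_{ijkl}&:=\big\langle\Psi_{ij}(0)\,(1+\mathcal L)^{-1}\Psi_{kl}(0)\big\rangle .
\end{aligned}
\end{equation}

\begin{proposition}\label{P:class}
If $b\in L^4(\Omega)$ and $f,g\in C_0^\infty(\Omega)$, then $\e^{-d}\Var(X_\e)$ converges to \eqref{D}.
\end{proposition}

\begin{proof}
Extend $\nabla\bar u$ and $\nabla\bar v$ by zero, and put
\[
R_\e(x):=\e^{-d}D_{x/\e}X+\partial_i\bar u(x)\,\partial_j\bar v(x)\,\Psi_{ij}(x/\e).
\]
The operator $(1+\mathcal L)^{-1}$ is a contraction on $L^2(\PP)$ and commutes with shifts. By the identity in \eqref{G1}, it is enough to show that $\int_{\R^d}\langle R_\e^2\rangle\,dx\to0$.

Fix $\eta>0$ and let $\Omega^\eta:=\{x\in\Omega:\delta(x)>\eta\}$. Interior estimates give $|\nabla\bar u|+|\nabla\bar v|\lesssim b$. Together with \eqref{S1}, Proposition \ref{P:cell} and \eqref{slow}, this shows that for small $\e$
\[
\int_{\R^d\setminus\Omega^\eta}\langle R_\e^2\rangle\lesssim\int_{\Omega\setminus\Omega^{2\eta}}b^4 .
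\]
On $\Omega^\eta$ the same estimates bound $\|R_\e(x)\|_4$ uniformly in $x$ and $\e$. The classical corrector theorem \cite{PV} states that
\[
\int_{\Omega^{\eta/2}}\big\langle|\nabla u_\e-(e_i+(\nabla\phi_i)(\cdot/\e))\partial_i\bar u|^2\big\rangle\to0,
\]
and likewise for $v_\e$. We insert this in \eqref{S1} and use the uniform continuity of $\nabla\bar u$ and $\nabla\bar v$ on $\Omega^{\eta/2}$. This gives $\int_{\Omega^\eta}\langle|R_\e|\rangle\to0$, and by interpolation $\int_{\Omega^\eta}\langle R_\e^2\rangle\to0$. Finally let $\eta\to0$.
\end{proof}

\subsection{Conical points}

\begin{proposition}\label{P:cone}
If $\Omega\subset\R^3$ has a conical point of exponent $\nu<1/4$, then \eqref{F} and \eqref{G} hold.
\end{proposition}

\begin{proof}
Put $Y_\e:=\e^{-1-2\nu}(X_\e-\langle X_\e\rangle)$. The limit defining $\kappa(f)$ exists by \eqref{B2}, and it is positive for $0\le f\not\equiv0$. By Lemma \ref{lem:det}(d) below,
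\begin{equation}\label{wcone}
\e^{-1-2\nu}w_z\lesssim(1+|z|)^{2\nu-2}.
\end{equation}
The right side is square summable over $\Z^3$ because $\nu<1/4$.

\step{1} \emph{Blow-up at the vertex.} Let $0\le f\not\equiv0$ and $U_\e(y):=\e^{-\nu}u_\e(\e y)$. Fix a point $y_0\in K$ and put $y_j:=2^jy_0$. By the Borel-Cantelli lemma, almost surely $\chi(y_j)\le\operatorname{dist}(y_j,\partial K)$ for all large $j$. For such $j$, \eqref{rel} at $x=\e y_j$ gives
\begin{equation}\label{norm}
\limsup_{\e\to0}\Big|\ln\frac{U_\e(y_j)}{\kappa(f)H_0(y_j)}\Big|\lesssim2^{-j\gamma}.
\end{equation}
By \eqref{B1} and the H\"older estimates, the family $U_\e$ is precompact for locally uniform convergence on $\overline K$ as $\e\to0$. Every limit $U$ is a positive $a$-harmonic function in $K$ that vanishes on $\partial K$. By \eqref{norm}, $U(y_j)/H_0(y_j)\to\kappa(f)$.

By scaling, \eqref{B2} holds in $K$ for all $r$. Letting $r\to\infty$ shows that any two such functions are proportional. Hence there is a unique one, $H$, with $H(y_j)/H_0(y_j)\to1$, and $U_\e\to\kappa(f)H$ almost surely. Caccioppoli's inequality upgrades this to convergence in $H^1(K\cap B_R)$ for every $R$. By linearity, the convergence holds for all $f\in C_0^\infty(\Omega)$.

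\step{2} \emph{Proof of \eqref{F}.} By \eqref{S1} and Step 1, almost surely for every $y$,
\[
D_yY_\e\to\kappa(f)\kappa(g)\Phi(y),\qquad\Phi(y):=-\int_Kc_0(y'-y)\,\big[\nabla H\cdot A'(G)\nabla H\big](y')\,dy' .
\]
By Proposition \ref{P:cell} and \eqref{wcone}, $\|D_yY_\e\|_4\lesssim(1+|y|)^{2\nu-2}$. So the convergence holds in $L^2(\PP)$ for each $y$, and then in $L^2(\R^3;L^2(\PP))$ by dominated convergence.

By \eqref{G1}, the family $Y_\e$ is Cauchy in $L^2(\PP)$. Taking $f=g=f_0$ and using that $D$ is closed, we obtain a centered variable $Z$ with $DZ=\Phi$. These two properties determine $Z$. Another use of \eqref{G1} gives \eqref{F} for all $f$ and $g$.

\step{3} \emph{Upper bound on the tails.} From now on $f=g=f_0$. Apply \eqref{conc} with $S=\Z^3$, $T=\{|z|\le r\}$ and $s=r^{3/2}$, where $r\ge1$. By \eqref{wcone},
\[
\e^{-1-2\nu}\sum_Tw_z\lesssim r^{1+2\nu},\qquad\e^{-1-2\nu}\Big(\sum_{S\setminus T}w_z^2\Big)^{1/2}\lesssim r^{2\nu-\frac12}.
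\]
Hence $\PP(|Y_\e|>Cr^{1+2\nu})\le e^{-r^3/2}$. Letting $\e\to0$, the same bound holds for $Z$.

\step{4} \emph{Lower bound on the tails.} Let $r\ge C_1$, $\e r\le r_1$ and $k:=\mp\tau1_{B_r}$ with $\tau\in(0,1)$. By \eqref{low} at $x_*=0$ and Lemma \ref{lem:det}(d), we have $\pm\langle DY_\e[k]\rangle\ge c\tau r^{1+2\nu}$. Then \eqref{S4} and \eqref{wcone} give
\[
\pm\langle Y_\e(\xi+k)\rangle\ge(c\tau-C\tau^2)\,r^{1+2\nu}.
\]
Fix $\tau$ small. By \eqref{S3}, $\|Y_\e(\xi+k)\|_2\lesssim r^{1+2\nu}$. The Paley-Zygmund inequality therefore gives
\[
\PP\big(\pm Y_\e(\xi+k)\ge cr^{1+2\nu}\big)\ge c .
\]
Since $\|k\|_{L^2}^2\lesssim r^3$, \eqref{G5} yields $\PP(\pm Y_\e\ge cr^{1+2\nu})\ge e^{-Cr^3}$. This passes to the limit $\e\to0$, and together with Step 3 it proves \eqref{G}.
\end{proof}

\pf{Theorem \ref{thm:1}}
Proposition \ref{P:var} gives \eqref{A}. Proposition \ref{P:clt} then gives \eqref{B} and \eqref{C}. The case $d\ne3$ follows from Lemma \ref{lem:det}(a). For $d=3$, take a conical point of exponent $\nu<1/4$ and use Lemma \ref{lem:det}(d).
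\qed

\pf{Theorem \ref{thm:2}}
Let $b\in L^4(\Omega)$. If \eqref{D} vanishes, the claim follows from Proposition \ref{P:class}. Otherwise $\Var(X_\e)\sim\e^d\sim V_\e$, and we combine that proposition with \eqref{clt} and Lemma \ref{lem:det}(c). The other assertions follow from \eqref{A} and Lemma \ref{lem:det}(b),(e).
\qed

\pf{Theorem \ref{thm:3}}
Combine \eqref{A}, \eqref{C}, Lemma \ref{lem:det}(d) and Proposition \ref{P:cone}.
\qed

\section{Appendix}\label{sec:5}

\begin{lemma}[the quantities $V_\e$ and $L_\e$]\label{lem:det}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain and $0<\e\ll1$.

\emph{(a)} Estimate \eqref{count} holds with some $\alpha>0$, and with some $\alpha>1/2$ if $d=2$.

\emph{(b)} If $d=2$ or $\Omega$ is $C^1$, then $b\in L^4(\Omega)$. In general, $V_\e\lesssim\e^{d-1+\alpha}$.

\emph{(c)} If $b\in L^4(\Omega)$, then $L_\e\to0$.

\emph{(d)} If $\Omega\subset\R^3$ has a conical point of exponent $\nu$, then $b(x)\sim|x|^{\nu-1}$, and $V_\e$ is comparable to the right side of \eqref{E}. Moreover, $L_\e\sim1$ if $\nu<1/4$, and $L_\e\to0$ if $\nu\ge1/4$.

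\emph{(e)} For $d\ge3$ and $s\in(d-1,d)$, there is a bounded Lipschitz domain with $V_\e\sim\e^s$.
\end{lemma}

\begin{proof}
By \eqref{slow}, a linear change of variables alters $b$, $V_\e$ and $L_\e$ by bounded factors. So we may assume $\bar a=I$. By the theorem of D.~Jerison and C.~Kenig \cite{JK95}, $h\in W_0^{1,p}(\Omega)$ for some $p>3$. One may take $p>4$ if $d=2$, and any $p<\infty$ if $\Omega$ is $C^1$. Hardy's inequality gives $b\in L^p(\Omega)$ for the same $p$.

(a) By \eqref{B3}, $b\lesssim\e^{\alpha-1}$ on $\{\delta>\e\}$, while $V_\e\gtrsim\e^d$. This gives \eqref{count}. If $d=2$, Morrey's embedding allows $\alpha=1-2/p>1/2$.

(b) The first claim was just shown. For the second, $V_\e\lesssim\e^{d}\e^{\alpha-1}\int_\Omega b^3$.

(c) By \eqref{ball},
\[
L_\e^2\lesssim\sup_{\delta(x)>\e}\Big(\frac\e{\delta(x)}\Big)^d\int_{B_{\delta(x)/2}(x)}b^4 .
\]
The first factor is small if $\delta(x)\ge\e^{1/2}$, and the second is small otherwise.

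(d) Near the vertex, $h\sim H_0$ by \eqref{B2}. Hopf's lemma and boundary gradient estimates give $H_0\sim|x|^{\nu-1}\delta$ there, and $h\sim\delta$ away from the vertex. So $b\sim|x|^{\nu-1}$ and
\[
V_\e\sim\e^3\int_\e^1t^{4\nu-2}dt .
\]
For $\nu\le1/4$, we have $\sup_{\{\delta>\e\}}\e^3b^2\sim\e^{1+2\nu}$. Hence $L_\e\sim1$ if $\nu<1/4$, and $L_\e\sim\ln^{-1/2}(1/\e)$ if $\nu=1/4$. For $\nu>1/4$, use (c).

(e) Let $\Omega'\subset\R^3$ have a conical point of exponent $\nu=(s-d+1)/4$, and let $h'$, $\delta'$, $b'$ be its associated functions. For $d=3$, take $\Omega=\Omega'$. For $d\ge4$, take $\Omega=\Omega'\times(0,1)^{d-3}$ and write $x=(x',x'')$. Let $\delta''$ be the distance from $x''$ to the boundary of the cube, so that $\delta=\min\{\delta',\delta''\}$.

Both $h'(x')$ and $\delta''(x'')$ are positive and superharmonic in $\Omega$. The maximum principle gives $h\lesssim\min\{h',\delta''\}$, and therefore $b\lesssim b'+1$. Near an interior point of the edge $\{x'=0\}$, \eqref{B2} gives $h\sim h'$, and therefore $b\sim b'$. Hence
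\[
V_\e\sim\e^d\int_{\{\delta'>\e\}}(b')^4dx'\sim\e^{d-1+4\nu}=\e^s .\qedhere
\]
\end{proof}

\end{document}
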